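# Log canonical centers and KSBA stability of mirror families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the mirror family over the toric variety of the secondary fan is a family of KSBA stable pairs, and that it induces a finite morphism to the moduli space. This verifies conjectures of Hacking–Keel–Yu and Keel–White–Yu. We deduce it from a duality theorem: the log canonical stratification of each fiber is opposite to that of the corresponding crepant model on the other side of the mirror. The duality, and the stability of the degenerate fibers, also hold for mirrors of compact Calabi–Yau varieties. No toric model is assumed.

## 1. Introduction

### 1.1. Context and overview

For a polarized toric variety, the closure of the linear system in the moduli space of KSBA stable pairs has toric normalization, described by the secondary fan [Ale]. Hacking, Keel and Yu conjectured that this persists far beyond toric geometry [HKY, Conjecture 1.2]. Consider triples $(X,E,\Theta)$ with $X$ smooth and projective, $E$ a simple normal crossing anticanonical divisor with a $0$-stratum, and $\Theta$ an ample divisor containing no $0$-stratum. The conjecture states that the KSBA compactification of each component of their moduli space is finitely covered by a complete toric variety.

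They also proposed a construction of the cover, which Keel, White and Yu carried out in all dimensions [KWY, Example 1.5]. The input is an *open maximal degeneration* $K\to S$: a crepant dlt model of a singularity $S$ of dimension $n+1$, with boundary cut out by a function. The output is a family of $n$-dimensional triples
$$(\overline{\mathcal X},\overline{\mathcal E},\Theta)\longrightarrow T$$
over the toric variety $T$ of the secondary fan $\mathrm{Sec}(K/S)$. The homogeneous coordinate rings of the fibers have a basis of theta functions, whose structure constants count non-archimedean disks. The divisor $\Theta$ is the zero locus of the sum of the theta functions of degree one.

Two statements are needed to obtain the conjecture in this way. The first is that the family consists of stable pairs and is finite over the moduli space. The second is that every component of the moduli space is dominated by such a family. For $n=2$, Alexeev, Argüz and Bousseau prove both, using the Gross–Siebert version of the construction [AAB]. In higher dimension the first statement is conjectured in [HKY, §1], and stability is conjectured again in [KWY, Example 1.5].

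Our main result, Theorem 5.3, proves the first statement. The precise setting, including the usual topological hypothesis on the dual complex, is given in §2.1.

**Theorem A.** *Let $K\to S$ be an open maximal degeneration of any dimension. For $0<\epsilon\ll1$, the mirror family $(\overline{\mathcal X},\overline{\mathcal E}+\epsilon\Theta)\to T$ is a family of KSBA stable pairs. The toric variety $T$ is projective, and the induced morphism from $T$ to the coarse KSBA moduli space is finite.*

We do not prove the second statement, so [HKY, Conjecture 1.2] itself is not settled here. By Theorem A, it holds for every component dominated by a mirror family.

Theorem A comes from a complete description of the log canonical centers of the fibers. Every fiber is of the form $\operatorname{Proj}R(W,t)$, where $(W,D_W)$ is a crepant model of $K$ and $t$ is a character of a group of curve classes. The theta functions $\vartheta_P$ are indexed by valuations $P$. Theorem 4.4 states:

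**Theorem B.** *For every crepant model $W$ and every $t$, there is an inclusion-reversing bijection between the log canonical centers of $(W,D_W)$ and the strata of $\operatorname{Proj}R(W,t)$, that is, its irreducible components and log canonical centers. The stratum attached to $Z\subset W$ is cut out by the theta functions $\vartheta_P$ for which the center of $P$ on $W$ does not contain $Z$.*

In particular the stratification does not depend on $t$. It also follows that the fibers over the dense torus have canonical singularities away from their boundary.

Theorem B holds equally for maximal degenerations of compact Calabi–Yau varieties. In that case Theorem 5.1 gives:

**Theorem C.** *Let $W\to\operatorname{Spec}\mathbb C[[s]]$ be a projective crepant model of a compact maximal degeneration, with reduced central fiber. For every $t$ and $0<\epsilon\ll 1$, the degenerate mirror $\operatorname{Proj}R(W,t)$, together with $\epsilon$ times its theta divisor, is a KSBA stable pair.*

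### 1.2. Motivation from mirror symmetry

When $K$ is toric, the models $W$ correspond to subdivisions of a lattice polytope, and $\operatorname{Proj}R(W,t)$ is the stable toric variety of the subdivision. Its strata are orbit closures, and exactly one monomial of degree one survives at each fixed point. This is why the sum of the monomials avoids all strata.

In general the structure constants are Laurent polynomials in $t$. They have positive coefficients, but they do vanish at special complex values of $t$. Such a cancellation could leave a cusp of the most degenerate fiber unsmoothed, and $\Theta$ could pass through it. On a normal surface with non-empty boundary, connectedness of the non-klt locus rules out a cusp. In higher dimension a curve of cusps can run into the boundary, so normality is no longer enough.

Our proof uses the non-vanishing of only one disk count, the straight line across a wall. Everything else comes from varying the model $W$. An unexpected center in one mirror forces unexpected centers in the mirrors of finer models, until we reach one that this count excludes.

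### 1.3. Outline of the paper

In §2 we construct the crepant models we need and list the properties of the structure constants.

In §3 we use degenerations to Stanley–Reisner schemes to attach to each log canonical center of the mirror a polyhedral subset of the skeleton, its *support*. Supports do not change when the model is refined.

In §4 we show that the minimal centers are supported on the boundary components of $W$. The argument is a descent on the codimension in $W$ of a counterexample. We then deduce Theorem B by extracting a single divisor.

In §5 we prove Theorems A and C.

### 1.4. Related work

Mirror algebras were constructed for surfaces in [GHK], with punctured curves in [GS], and with non-archimedean disks in [KY, KWY]. A construction from loop spaces is given in [Bud].

The family over the secondary fan is due to [HKY], for the canonical bundle of a Fano manifold whose log Calabi–Yau open subset contains a torus. There the generic fiber is shown to be stable. For del Pezzo surfaces, all fibers are shown to be stable and the map to moduli finite. In [KWY] the fibers $(X,E)$ are shown to be semi-log-canonical, and normal over the dense torus. For $n=2$, the analogue of Theorem A and the description of the irreducible components are in [AAB, §7].

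Several of our tools come from these works. The degeneration to a Stanley–Reisner scheme in Proposition 3.2 appears in [GHK, KY, HKY, KWY]. The local equation in Proposition 4.1 is the one used for normality in [AAB, §7]. Twisting valuations by a torus is a standard device in K-stability [Xu].

Blum and Liu construct bases adapted to all log canonical places of a Calabi–Yau pair [BL]. They do not identify these bases with theta functions, and we do not use their results.

## 2. Crepant models and disk counts

In this section we fix the setting, describe three ways of modifying a crepant model, and recall the mirror construction. The minimal model program for excellent $\mathbb Q$-schemes is provided by [LM], and resolution of singularities by [Tem].

### 2.1. Maximal degenerations

Let $S$ be the spectrum of a complete normal local $\mathbb C$-algebra with residue field $\mathbb C$, and let $s\ne0$ lie in its maximal ideal. Let $K\to S$ be a projective morphism from a normal $\mathbb Q$-factorial scheme of dimension $n+1\geq2$. We assume that $D=\operatorname{div}(s)$ is reduced and that $(K,D)$ is dlt. We also assume that $V=K\setminus D$ is regular and carries a volume form $\Omega$ with $\operatorname{div}_K\Omega=-D$. There are two cases.

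- In the *open case*, $K\to S$ is birational and is an isomorphism over $\{s\neq0\}$.
- In the *compact case*, $S=\operatorname{Spec}\mathbb C[[s]]$ and $V$ is geometrically connected.

Let $\Sigma$ be the cone complex of log canonical places of $(K,D)$, and $\Sigma(\mathbb Z)$ the set of its integer-valued points. For $P\in\Sigma$ and a $\mathbb Q$-Cartier divisor or an ideal $H$, we write $P(H)$ for the value of $P$ on $H$. We also regard $H$ as the function $P\mapsto P(H)$ on $\Sigma$.

Put $h(P)=P(s)$ and $\Delta=\{h=1\}$, so that $\Delta$ is the dual complex of $D$. Let $\partial\Delta$ be the set of points of $\Delta$ whose center on $S$ is not the closed point. It is empty in the compact case.

**Definition 2.1.** We call $K\to S$ a *maximal degeneration* if $\Delta$ is an $n$-dimensional rational homology manifold with boundary $\partial\Delta$, with the rational homology of a ball in the open case and of a sphere in the compact case.

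This condition makes the Stanley–Reisner fiber a Calabi–Yau pair. It holds when $\Delta$ is a disk, as in [AAB]. By [KX] it holds for the canonical bundle of any Fano manifold with a simple normal crossing anticanonical divisor having a $0$-stratum. We fix a maximal degeneration from now on.

A *model* is a normal integral projective $S$-scheme $W$ with an identification of $\{s\ne0\}\subset W$ with $V$. In the open case $S$ is a model. We write $D_W$ for the reduced divisor $W\setminus V$. A *boundary divisor* is a divisor, of any sign, supported on $D_W$. A component of $D_W$ is *essential* if $\Omega$ has a pole along it.

The model is *crepant* if all components of $D_W$ are essential. Then $K_W+D_W\sim0$, the pair $(W,D_W)$ is log canonical, and $(W,D_W-\epsilon\operatorname{div}s)$ is klt for small $\epsilon>0$.

The model is *snc* if $(W,D_W)$ is a simple normal crossing pair and the non-empty intersections of components of $D_W$ are connected. The essential components of an snc model triangulate $\Sigma$.

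We write $c_W(P)$ for the center of $P$ on $W$, a closed irreducible subset. For any snc model over $W$, this center is constant on the interior of each cone and can only grow on the faces. If $W$ is crepant, the sets $c_W(P)$ with $P\neq0$ are the log canonical centers of $(W,D_W)$. A *vertex of $W$* is a ray of $\Sigma$ whose center on $W$ is a divisor. We do not distinguish between a ray and its point in $\Delta$.

A morphism of models $W'\to W$ is *admissible* if some boundary divisor on $W'$ is relatively ample. Compositions of admissible morphisms are admissible. By flattening and resolution, any finite set of models over $W$ is dominated by an snc model admissible over $W$.

### 2.2. Modifications of crepant models

Throughout this subsection $W$ is a crepant model.

**Lemma 2.2 (Extraction).** *Let $w$ be a rational ray of $\Sigma$ which is not a vertex of $W$, and let $Z=c_W(w)$. There is an admissible crepant model $W'\to W$, isomorphic to $W$ away from $Z$, whose only new vertex is $w$. The corresponding divisor $D_w$ is $\mathbb Q$-Cartier, and is the set-theoretic preimage of $Z$.*

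*Proof.* For small $\epsilon$, the log discrepancy of $w$ for the klt pair $(W,D_W-\epsilon\operatorname{div}s)$ is less than one. Hence $w$ can be extracted with $-D_w$ relatively ample; see [Kol13, Corollary 1.39] and [LM]. Then $W'$ is the blow-up of a valuation ideal of $w$, and this ideal has zero set $Z$. ∎

For a $\mathbb Q$-Cartier boundary divisor $B$, choose a Cartier multiple $kB$. The *cut* of $W$ by $B$ is the normalized blow-up of the fractional ideal $\mathcal O_W+\mathcal O_W(-kB)$. Locally it is the normalized graph of a local equation $b:W\dashrightarrow\mathbb P^1$ of $kB$.

**Lemma 2.3 (Cuts).** *Let $W'$ be obtained by cutting $W$ successively by $B_1,\dots,B_d$. Let $P\in\Sigma$ satisfy $P(B_i)=0$ for all $i$.*

i) *The model $W'$ is crepant, and admissible over $W$.*

ii) *If $c_{W'}(Q)\supset c_{W'}(P)$, then $Q(B_i)=0$ for all $i$.*

iii) *Suppose that, for some snc model over $W$, the functions $B_i$ are linearly independent on the cone containing $P$ in its interior. Then $\dim c_{W'}(P)=\dim c_W(P)+d$.*

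*Proof.* For i) and ii) we may take $d=1$. The fibers of $W'\to W$ have dimension at most one. So an exceptional divisor lies over a point of codimension two at which $b$ has both zeros and poles. At this point $(W,D_W)$ is a log canonical surface pair with two boundary branches, hence is toroidal [Kol13, §3.3]. The function $b$ is a monomial times a unit, so the blow-up is toroidal. This proves i).

On $W'$, the pullback of $kB$ is a difference of two disjoint effective Cartier divisors. If $P(B)=0$, neither of them contains $c_{W'}(P)$. This proves ii).

In iii), the residues of $b_1,\dots,b_d$ in the residue field of the monomial valuation $P$ are algebraically independent over the function field of the corresponding stratum. They are therefore algebraically independent over the function field of $c_W(P)$. ∎

**Lemma 2.4.** *Let $Y_0\to W$ be an admissible snc model. The triangulation of $\Sigma$ defined by $Y_0$ is also defined by each of the following:*

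i) *a crepant dlt model admissible over $W$;*

ii) *an snc model admissible over $W$, whose essential one-dimensional strata meet no inessential component.*

*Proof.* The divisor $K_{Y_0}+D_{Y_0}$ is equivalent to an effective exceptional divisor whose support is the union of the inessential components. Run its minimal model program over $W$, with scaling of an ample boundary divisor $A$. This contracts exactly the inessential components and does not touch the generic points of the essential strata. It ends with a $\mathbb Q$-factorial crepant dlt model on which the transform of $A$ is nef over $W$.

Only finitely many models arise as $A$ varies. So on one of them, $Y'$, the boundary divisors nef over $W$ form a cone with non-empty interior. Let $Y'\to W^\flat$ be the contraction over $W$ defined by a rational point of this interior. Then $W^\flat$ is admissible over $W$.

Every contracted curve has degree zero on every boundary component. Hence these components remain $\mathbb Q$-Cartier on $W^\flat$, and a fiber which meets one of them is contained in it. A fiber meeting a one-dimensional stratum $C$ is therefore contained in $C$. But $C$ is not contracted, since it meets a component which does not contain it. Thus $Y'\to W^\flat$ is an isomorphism near all one-dimensional strata, and so at the generic points of all strata. This proves i).

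We claim that $(W^\flat,D_{W^\flat})$ has simple normal crossings along each such $C$; compare [NXY]. This is clear at the $0$-strata. Near any other point of $C$, take the abelian cover, étale in codimension one, on which the $n$ components containing $C$ become Cartier. It is dlt, and these $n$ Cartier divisors cut out a regular curve. So the cover is an snc pair, with coordinates $x_1,\dots,x_n,y$ on which the group acts diagonally. The form $\Omega$ is invariant, and is a unit times $d\log x_1\wedge\dots\wedge d\log x_n\wedge dy$. Hence the group fixes $y$, and so fixes the curve pointwise. As the cover is étale over the generic point of $C$, the group is trivial.

Resolving $W^\flat$ by blow-ups outside its snc locus now gives ii). ∎

For a log canonical center $Z$ of $W$, define its *cell*
$$\Sigma_Z=\{P\in\Sigma: c_W(P)\supset Z\}.$$
It is a subcomplex for every snc model over $W$.

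**Lemma 2.5.** *The set $\Sigma_Z\cap\Delta$ is connected and contains a vertex of $W$.*

*Proof.* The center $Z$ lies in a component of $D_W$, which gives the vertex. On a crepant dlt model over $W$, the fiber over the generic point of $Z$ is connected. It is covered by the boundary components whose rays lie in $\Sigma_Z$. If two of them meet in this fiber, they share a stratum whose cone lies in $\Sigma_Z$. ∎

### 2.3. Structure constants

Let $Y$ be an snc model and $N_1(Y)$ the group of numerical classes of proper curves in $Y$. For $P_1,P_2,Q\in\Sigma(\mathbb Z)$ and effective $\beta\in N_1(Y)$, let $\chi_Y(P_1,P_2,Q,\beta)$ be the count of disks in [KWY, Construction 1.10]. These disks have class $\beta$, two punctures with contact orders $P_1,P_2$, and boundary direction $Q$.

We only use *contracted* classes, by which we mean classes whose pushforward to some model is zero. In the open case every class is contracted on $S$. A disk of contracted class contains no complete curve of $V$, so these counts are non-negative integers.

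We use the following properties of the construction of [KWY], which generalizes [KY].

**(M1)** The rule $\vartheta_{P_1}\vartheta_{P_2}=\sum_{Q,\beta}\chi_Y(P_1,P_2,Q,\beta)z^\beta\vartheta_Q$ is commutative and associative, with unit $\vartheta_0$ [KWY, Theorem 1.11].

**(M2)** If $Y'\to Y$ is a morphism of snc models, $\chi_Y(P_1,P_2,Q,\beta)$ is the sum of the $\chi_{Y'}(P_1,P_2,Q,\beta')$ over the classes $\beta'$ mapping to $\beta$.

**(M3)** The terms with $\beta=0$ give the Stanley–Reisner ring of the triangulation defined by $Y$.

**(M4)** (Convexity.) Suppose $\chi_Y(P_1,P_2,Q,\beta)\neq0$ with $\beta$ contracted. Then every effective divisor $H$ on $Y$ satisfies
$$H\cdot\beta\ \geq\ P_1(H)+P_2(H)-Q(H),$$
and equality holds for boundary divisors.

**(M5)** (Straight lines.) Let $C$ be a proper essential one-dimensional stratum of $Y$ which meets no inessential component and has contracted class. Let $e_1,\dots,e_n$ generate its cone $\rho$, and put $e=\sum e_i$. Let $a,b$ be the remaining generators of the two maximal cones containing $\rho$. For $m\gg0$,
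$$\chi_Y\Big(a+me,\ b+me,\ 2me-\sum_i(D_{e_i}\cdot C)e_i,\ [C]\Big)>0 .$$

Since (M4) and (M5) carry the geometry, we recall why they hold; see also [KY, §15].

For a boundary divisor $H$, the number $H\cdot\beta$ is the number of points of the disk on $H$, minus the winding number $Q(H)$ of its boundary circle. For a general $H$, blow up strata until its strict transform $H'$ contains no essential stratum. The boundary circle reduces to a $0$-stratum, so $H'\cdot\beta$ is the number of points of the disk on $H'$. This is non-negative, because the disk passes through a generic point of $V$.

For (M5), blow up both $0$-strata of $C$ repeatedly, so that its conormal bundle becomes ample. The log tangent bundle is trivial on $C$, so the formal neighborhood of $C$ is then toric [NXY]. The toric rational curve with the three given contact orders provides a disk in this neighborhood.

## 3. Supports of log canonical centers

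In this section we define the mirror of a model and show that admissible morphisms induce degenerations of mirrors. We use these degenerations to locate the log canonical centers of the mirror inside $\Sigma$.

### 3.1. The mirror of a model

Let $W$ be a model, $Y\to W$ an snc model, and $t:N_1(Y)\to\mathbb C^*$ a character. We use the same letter for the pullback of $t$ to higher models. Define
$$R(W,t)=\bigoplus_{P\in\Sigma(\mathbb Z)}\mathbb C\,\vartheta_P,\qquad \vartheta_{P_1}\vartheta_{P_2}=\sum_{Q}\ \sum_{\beta\mapsto0\text{ on }W}\chi_Y(P_1,P_2,Q,\beta)\,t(\beta)\,\vartheta_Q .\tag{3.1}$$
By (M2) we may replace $Y$ by a higher model, and so assume that it carries a boundary divisor $A$ ample over $W$. By (M4), the points $P_1,P_2$ determine $h(Q)$, and $P_1,P_2,Q$ determine $A\cdot\beta$. Hence the sum is finite. The effective classes contracted on $W$ form a face, so the product is associative by (M1).

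**Lemma 3.1.** *Suppose $\vartheta_Q$ occurs in (3.1).*

i) *For every $\mathbb Q$-Cartier boundary divisor $B$ on $W$, we have $Q(B)=P_1(B)+P_2(B)$.*

ii) *For every non-zero ideal $\mathfrak b\subset\mathcal O_W$, we have $Q(\mathfrak b)\geq P_1(\mathfrak b)+P_2(\mathfrak b)$.*

*Proof.* A divisor pulled back from $W$ has degree zero on $\beta$. Apply (M4) to $B$, and to a general member of a sufficiently ample linear system on $W$ with base ideal $\mathfrak b$. ∎

Thus $R(W,t)$ is graded by $h$ and by every $\mathbb Q$-Cartier boundary divisor. We write
$$X(W,t)=\operatorname{Spec}R(W,t),\qquad \overline X(W,t)=\operatorname{Proj}R(W,t),$$
where Proj is taken with respect to $h$. We mostly work on the cone $X=X(W,t)$.

In the open case, apply Lemma 3.1 ii) to the maximal ideal of $S$. It shows that the $\vartheta_P$ with $P$ centered at the closed point of $S$ span an ideal. Let $E\subset X$ be the corresponding subscheme. In the compact case put $E=\emptyset$.

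Let $W'\to W$ be admissible, with relatively ample Cartier boundary divisor $A$. Replacing $t(\beta)$ by $t(\beta)u^{A\cdot\beta}$ in (3.1) gives a free $\mathbb C[u]$-algebra $\mathcal R$, and a family $(\mathcal X,\mathcal E)\to\mathbb A^1_u$. Its central fiber is $\mathcal X_0=X(W',t)$. By (M4), rescaling each $\vartheta_P$ by $u^{-P(A)}$ identifies the family over $u\neq0$ with $X\times\mathbb G_m$.

**Proposition 3.2.** *The ring $R(W,t)$ is finitely generated and Cohen–Macaulay, and $(X,E)$ is semi-log-canonical. The sheaf $\omega_X(E)$ is generated by a form of degree zero for all the above gradings. For $W'\to W$ admissible, the pair $(\mathcal X,\mathcal E+\mathcal X_0)$ is semi-log-canonical, and its log canonical sheaf is generated by the product of this form with $du/u$.*

*Proof.* For an snc model the ring is a Stanley–Reisner ring, by (M3). By Definition 2.1 it is Cohen–Macaulay, and the ideal of $E$ is its multigraded canonical module [BH, §§5.3–5.7]. Its normalization is a union of affine spaces, on which the conductor and $E$ together form the toric boundary. So the first two assertions hold for snc models.

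Now suppose that they hold for $W'$. Give $u$ weight one and $\vartheta_P$ weight $P(A)+kh(P)$, with $k\gg0$. Then $\mathcal R$ is positively graded, so it inherits finite generation and the Cohen–Macaulay property from $\mathcal R/u$.

The ideal of $\mathcal E$ is flat over $\mathbb C[u]$ and reduces to the canonical module. It is therefore the relative canonical module, compatibly with all gradings [BH, §3.3]. Inversion of adjunction [Kol23, Theorem 2.3] shows that $(\mathcal X,\mathcal E+\mathcal X_0)$ is semi-log-canonical near the origin, hence everywhere. Restricting to $u=1$ gives the assertions for $W$. Every model admits an admissible snc model, so we are done. ∎

### 3.2. Centers and their supports

A *center* of $X$ is an irreducible component of $X$ or a log canonical center of $(X,E)$. Centers are homogeneous for all the gradings. We disregard the origin, which is always a log canonical center. A *line* is a center of dimension one.

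We use the following standard facts about semi-log-canonical pairs; see [Fuj, Theorem 1.2] and [Kol13, Theorems 4.9 and 4.40, Corollary 4.42, Chapters 5 and 7].

**(L1)** The scheme-theoretic intersection of two unions of centers is a reduced union of centers.

**(L2)** If $\mathcal X_0$ is Cartier and $(\mathcal X,\mathcal E+\mathcal X_0)$ is semi-log-canonical, its centers contained in $\mathcal X_0$ are the centers of $(\mathcal X_0,\mathcal E|_{\mathcal X_0})$.

**(L3)** Let $F$ be a stratum of a dlt modification of the normalization. Every center contained in the image of $F$ is the image of a stratum of $F$. If the pair is projective with trivial log canonical class, the minimal strata of $F$ are $\mathbb P^1$-linked.

Let $N$ be a union of centers of $X(W,t)$, and let $W'\to W$ be admissible. The closure of $N\times\mathbb G_m$ is a union of centers of $(\mathcal X,\mathcal E+\mathcal X_0)$. By (L1) and (L2), its fiber over $u=0$ is a reduced union of centers of $X(W',t)$. We call it the *limit* of $N$. Its ideal is the initial ideal $\operatorname{in}_A(I_N)$, formed from the terms with largest $P(A)$.

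If $W'$ is snc, the limit is the Stanley–Reisner scheme of a subcomplex. We denote the underlying subset of $\Sigma$ by $|N|$, and call it the *support* of $N$.

**Proposition 3.3.** *The support is independent of the admissible snc model and of $A$. Moreover:*

i) *The $\vartheta_P$ with $P\in|N|\cap\Sigma(\mathbb Z)$ form a basis of $\mathcal O(N)$. If $N$ is irreducible, $|N|$ has pure dimension $\dim N$.*

ii) *Supports commute with unions and intersections. We have $N_1\subset N_2$ if and only if $|N_1|\subset|N_2|$.*

iii) *The limit of $N$ along any admissible morphism has the same support as $N$.*

iv) *The projectivization of $N$ is connected if and only if $|N|\cap\Delta$ is connected.*

*Proof.* Work in a fixed degree. If $\operatorname{in}_A(I_N)$ is spanned by theta functions, then it does not change under small perturbations of the function $A$.

On a given admissible snc model, this holds for every ample boundary $\mathbb Q$-divisor. These divisors form a convex cone, so the initial subspace is the same for all of them. Given two such models with ample divisors $A_1,A_2$, take a third dominating both, with ample divisor $A_3$. Then $A_i$ and $A_i+\delta A_3$ have the same initial subspace for small $\delta>0$, and both $A_i+\delta A_3$ are ample on the third model. This proves independence.

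Part iii) follows in the same way from $\operatorname{in}_{A'}\operatorname{in}_A=\operatorname{in}_{A+\delta A'}$. Parts i) and iv) hold because the limit is flat and reduced. Limits commute with unions. The remaining claims in ii) follow from (L1) by comparing Hilbert functions. ∎

In particular, the support of a line is a ray, and distinct lines have distinct supports.

**Proposition 3.4.** *Let $Z$ be a log canonical center of a crepant model $W$. The $\vartheta_P$ with $P\notin\Sigma_Z$ span an ideal of $R(W,t)$. The subscheme $X_Z$ it defines is a reduced union of centers, with support $\Sigma_Z$.*

*Proof.* Let $\mathfrak b$ be the ideal of the union of the log canonical centers of $W$ which do not contain $Z$. Then $P(\mathfrak b)=0$ exactly when $P\in\Sigma_Z$. The first claim follows from Lemma 3.1.

Let $W'$ be the normalized blow-up of $\mathfrak b$. It is admissible, with $P(A)=-P(\mathfrak b)$. The rescaling $\vartheta_P\mapsto u^{P(\mathfrak b)}\vartheta_P$ defines a birational morphism $\mathcal X\to X\times\mathbb A^1$. By Proposition 3.2 it is crepant, when the central fibers are included in the boundaries. So the image of $\mathcal X_0$ is a union of centers of $X$, by (L2).

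This image is $X_Z$. Indeed, $\mathcal O(X_Z)$ is the degree zero part of the reduced ring $R(W',t)$ for the non-negative grading by $P(\mathfrak b)$. Finally, the ideal of $X_Z$ is spanned by theta functions, so it equals its initial ideal. ∎

Taking $Z$ to be a divisor, we see that every vertex of $W$ is the support of a line.

**Lemma 3.5.** *Let $N$ be a union of centers of $X(W,t)$.*

i) *Every center contains a line.*

ii) *If $|N|\cap\Delta$ is connected, any two distinct lines in $N$ are joined by a chain of two-dimensional centers in $N$, consecutive ones sharing a line.*

iii) *If $B$ is a $\mathbb Q$-Cartier boundary divisor on $W$, the maximum of $B$ on $|N|\cap\Delta$ is attained on the support of a line in $N$.*

*Proof.* The normalization of each component of $\overline X(W,t)$ is a projective log canonical pair with $\mathbb Q$-trivial log canonical class. We first check that its dlt modifications have $0$-strata.

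Degenerate to an snc model. The normalization of the corresponding component of $\operatorname{Proj}\mathcal R$, with the central fiber added to the boundary, is crepant birational to the product of our pair with $(\mathbb A^1,0)$. It has an $n$-dimensional toric pair as a boundary component, so its dual complex has dimension $n$. Hence the dual complex of our pair has dimension $n-1$.

By (L3), all minimal strata are now points, and the $0$-strata of any stratum are connected by one-dimensional strata. This gives i). It also gives ii) for irreducible $N$, and the general case follows from (L1) and i).

For iii) we may assume that $N$ is irreducible and that $B$ is non-constant on $|N|\cap\Delta$. Then $B$ defines a non-trivial $\mathbb G_m$-action on the projectivization of $N$. Choose an equivariant dlt modification and a stratum $F$ mapping onto this projectivization. The stratum $F$ is equivariantly birational to a product $F_0\times\mathbb P^1$.

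The crepant transform of its boundary is invariant, has coefficients at most one, and has degree two on $\mathbb P^1$. So both $F_0\times\{0\}$ and $F_0\times\{\infty\}$ are log canonical places. One of them maps onto the Proj of the subring of $\mathcal O(N)$ on which $B/h$ is maximal. This locus is therefore a center, and any line in it has the required support. ∎

## 4. The log canonical stratification of the mirror

In this section we prove Theorem B. We first treat centers of codimension one in §4.1. We then classify the lines in §§4.2–4.3, and all centers in §4.4.

### 4.1. Centers of codimension one

**Proposition 4.1.** *Let $W$ be crepant, and let $N$ be a center of codimension one in $X(W,t)$. Then no point of $|N|$ has a closed point of $W$ as its center.*

*Proof.* Take $Y\to W$ as in Lemma 2.4 ii), with ample boundary divisor $A$, and form the degeneration $\mathcal X$. If the claim fails, $|N|$ contains an $n$-dimensional cone $\rho$ whose stratum $C\subset Y$ is contracted to a closed point of $W$. In particular $N\not\subset E$.

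Use the notation of (M5). Let $\sigma_a,\sigma_b$ be the maximal cones containing $\rho$, and $y_a,y_b\in C$ their $0$-strata. Put
$$P_a=a+me,\qquad P_b=b+me,\qquad j=A\cdot C>0 .$$
We compute $\vartheta_{P_a}\vartheta_{P_b}$ in $\mathcal R$ modulo $u^{j+1}$.

Suppose $\chi_Y(P_a,P_b,Q,\beta)\ne0$, where $\beta$ is contracted on $W$ and $A\cdot\beta\leq j$. Such classes $\beta$ lie in a finite set independent of $m$. Hence, for $m\gg0$, all the numbers $Q(D_{e_i})=2m-D_{e_i}\cdot\beta$ are positive. Thus $Q$ lies in $\sigma_a\cup\sigma_b$, say in $\sigma_b$.

Assume that $\beta\neq[C]$. Both classes are contracted on $W$, and $A\cdot\beta\leq A\cdot C$. Perturbing $A$ and adding a divisor from $W$, we find an ample divisor $L$ on $Y$ with $L\cdot\beta<L\cdot C$. After replacing $L$ by a multiple, there is $H\in|L|$ with $H|_C=(L\cdot C)\,y_a$. As $H$ avoids $y_b$, we have $P_b(H)=Q(H)=0$. For $m>L\cdot C$ we have $P_a(H)=L\cdot C$. Then (M4) gives $L\cdot\beta\geq L\cdot C$, a contradiction.

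So for $m\gg0$ only $\beta=[C]$ contributes, and $Q$ is the interior point of $\rho$ given in (M5). Therefore
$$\vartheta_{P_a}\vartheta_{P_b}\equiv\gamma\,u^j\vartheta_Q\pmod{u^{j+1}},\qquad\gamma\neq0 .$$
The constant $\gamma$ is a positive integer times $t([C])$, so no cancellation can occur for any $t$.

Let $\eta$ be the generic point of the stratum of $\mathcal X_0$ given by $\rho$. The function $\vartheta_Q$ is a unit at $\eta$, and $\vartheta_{P_a},\vartheta_{P_b},u$ generate the maximal ideal of the two-dimensional ring $\mathcal O_{\mathcal X,\eta}$. Its completion is therefore the normal singularity $xy=u^j\cdot(\text{unit})$. The closure of $N\times\mathbb G_m$ is a divisor through $\eta$. Hence $X$ is regular at the generic point of $N$. Since $N\not\subset E$, it is not a center. ∎

### 4.2. Moving a line

Call a line of $X(W,t)$ *unexpected* if its support $v$ is not a vertex of the crepant model $W$. Its *depth* is the codimension $c\geq2$ of $c_W(v)$ in $W$.

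The set of points of $\Delta$ with center $c_W(v)$ can have dimension smaller than $c-1$. The next result removes this difficulty, and also excludes depth two.

**Proposition 4.2.** *Suppose that $X(W,t)$ has an unexpected line $x$ of depth $c$. Then $c\geq3$. Moreover, there are a crepant model $W_2$ and an unexpected line of $X(W_2,t)$ of depth $c$, with support $v_2$, such that*
$$\dim\{P\in\Delta: c_{W_2}(P)=c_{W_2}(v_2)\}\geq c-1 .$$

*Proof.* Let $v$ be the primitive generator of $|x|$. Put $Z=c_W(v)$ and $d=\dim Z=n+1-c$.

*Step I: boundary divisors which cut $Z$ down to a point.* Put $Z_0=Z$. Suppose that we have a log canonical center $Z_{i-1}$ of dimension $d-i+1>0$. Choose a rational ray in the interior of a maximal cone, whose center is a closed point of $Z_{i-1}$. Extract it by Lemma 2.2, and call the exceptional divisor $B_i$. Let $Z_i$ be an irreducible component of the intersection of $B_i$ with the strict transform of $Z_{i-1}$.

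On any crepant dlt model above, a stratum dominating $Z_{i-1}$ meets the pullback of $B_i$ in a union of strata, and one of these dominates $Z_i$. In particular $Z_i$ is a log canonical center, of dimension $d-i$.

After $d$ steps we obtain an admissible crepant model $W_1\to W$, which is an isomorphism at the generic point of $Z$. It carries effective $\mathbb Q$-Cartier boundary divisors $B_1,\dots,B_d$, the pullbacks of the divisors just constructed. None of them contains the strict transform of $Z$. We replace $Z$ by this strict transform and $x$ by its limit, and we regard $B=(B_1,\dots,B_d)$ as a map $\Sigma\to\mathbb R_{\geq0}^d$. It vanishes on $\Sigma_Z$.

Fix a triangulation of $\Sigma$ having $v$ as a ray and coming from an admissible snc model over $W_1$. By Lemma 2.4 it also comes from a crepant dlt model. Since $v$ is not a vertex, Lemma 2.5 gives a two-dimensional cone $\kappa_0\subset\Sigma_Z$ containing $v$. Its stratum dominates $Z$.

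By the remark above there are cones $\kappa_0\subset\kappa_1\subset\dots\subset\kappa_d$ whose strata dominate $Z_0,\dots,Z_d$. The function $B_i$ vanishes on $\kappa_{i-1}$ but not on $\kappa_i$. Hence $B$ has rank $d$ on a maximal cone $\sigma\supset\kappa_d$.

Let $X'$ be the irreducible component of $X(W_1,t)$ whose support contains $\sigma$. Choose a rational point $\lambda\in B(\sigma)$ which does not lie in $B(\kappa)$ for any cone $\kappa$ on which $B$ has rank less than $d$.

*Step II: a center which retracts onto $x$.* The ring $\mathcal O(X')$ is graded by $B$. We write $\mathcal O(X')_0$ for its part of weight zero. The line $x$ lies in $X'$, and $\mathcal O(x)$ has weight zero.

By (L3), there is a log canonical place $\nu$ on $X'$ with center $x$. It is invariant under the grading torus. Choose homogeneous generators $f_1,\dots,f_r$ of $\mathcal O(X')$, of weights $\mu_1,\dots,\mu_r$. Minimize $\sum a_i\nu(f_i)$ over all $a_i\geq0$ with $\sum a_i\mu_i=\lambda$. By linear programming duality, there are a rational minimizer $(a_i)$ and a rational linear form $\xi$ such that
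$$\nu(f_i)\geq\xi(\mu_i)\ \text{ for all } i,\qquad\text{with equality if } a_i>0 .$$

Let $\nu'$ be the twist of $\nu$ defined by $\nu'(f)=\nu(f)-\xi(\mu)$ for $f$ homogeneous of weight $\mu$. The volume form has weight zero, so twisting does not change log discrepancies. The valuation $\nu'$ is non-negative on $\mathcal O(X')$. Its center $N$ is therefore a center of $X(W_1,t)$.

The valuations $\nu$ and $\nu'$ agree on $\mathcal O(X')_0$. Hence $\mathcal O(N)_0=\mathcal O(x)$, and by Proposition 3.3,
$$|N|\cap\{B=0\}=\mathbb R_{\geq0}\,v .\tag{4.1}$$
As $B$ vanishes on $\kappa_0\subset|X'|$, we have $N\neq X'$.

On the other hand, a monomial $\prod f_i^{ka_i}$ of weight $k\lambda$ does not vanish on $N$, and neither does $\vartheta_v$. Considering products of their powers, we see that $|N|$ meets $\{P\in\Delta:B(P)=\delta\lambda\}$ for all small rational $\delta>0$. By (4.1) and compactness, for small $\delta$ this intersection lies in the open star of $v$. Fix such a $\delta$, and put
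$$L=\{P\in\Delta: B(P)=\delta\lambda,\ P\text{ lies in the open star of }v\}.$$

*Step III: the points of $L$ have closed centers on $W_1$.* A point $P\in L$ lies in the interior of a cone $\kappa$ containing $v$. By the choice of $\lambda$, the map $B$ has rank $d$ on $\kappa$. As $B(v)=0$, the map $(h,B)$ has rank $d+1$ on $\kappa$. In particular $L$ has dimension $n-d=c-1$ at each of its points.

Choose $P'$ in the interior of $\kappa$ such that the numbers $B_i(P')$ are linearly independent over $\mathbb Q$. It induces a monomial valuation on the divisor corresponding to $v$, which we restrict to the function field of $Z$. This restriction has center $c_{W_1}(P)$. It takes the value $B_i(P')$ on $B_i|_Z$, so its rational rank is at least $d=\dim Z$. By Abhyankar's inequality, $c_{W_1}(P)$ is a closed point.

*Step IV: conclusion.* Take $P\in L\cap|N|$. Its cone has dimension at least $d+1$, so $\dim N\geq d+1$. If $c=2$, then $d+1=n$, and $N$ has codimension one because $N\ne X'$. This contradicts Proposition 4.1 and Step III. Thus $c\geq3$.

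Let $W_2$ be obtained by cutting $W_1$ by the $d$ divisors $B_i-\delta\lambda_i\operatorname{div}s$. By Lemma 2.3 iii) and Step III, every point of $L$ has a center of dimension $d$ on $W_2$.

Let $N_2$ be the limit of $N$, and let $Z_2=c_{W_2}(P)$. The union of centers $N_2\cap X_{Z_2}$ has support $|N|\cap\Sigma_{Z_2}$. This contains $P$, and by Lemma 2.3 ii) its intersection with $\Delta$ lies in $L$. By Lemma 3.5 i), there is a line with support $v_2\in L$. It is unexpected of depth $c$.

The points of $L$ near $v_2$ have centers contained in $c_{W_2}(v_2)$ and of the same dimension. So these centers are equal to $c_{W_2}(v_2)$, which proves the last assertion. ∎

### 4.3. Classification of the lines

**Theorem 4.3.** *For every crepant model $W$ and every $t$, the supports of the lines of $X(W,t)$ are exactly the vertices of $W$.*

*Proof.* By Proposition 3.4 every vertex occurs. Suppose that unexpected lines exist, and let $c$ be their minimal depth over all crepant models. By Proposition 4.2, $c\geq3$, and we may choose $W$ and an unexpected line of depth $c$ with the following property. If $v$ is its support and $Z=c_W(v)$, then the points of $\Delta$ with center $Z$ form a set of dimension at least two.

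Let $N$ be the union of the two-dimensional centers contained in $X_Z$. Then $G=|N|\cap\Delta$ is a finite graph. By Lemma 2.5, Proposition 3.4 and Lemma 3.5 ii), it contains an embedded path from $v$ to a vertex of $W$.

Choose a rational point $w\in\Delta\setminus G$ with center $Z$, and let $W'\to W$ extract it. Let $N'$ be the limit of $N$. The center on $W'$ of each point of $G$ has codimension at most $c$. The ray $v$ still supports an unexpected line, so by minimality its center on $W'$ has codimension exactly $c$.

The points whose center on $W'$ has codimension less than $c$ form a closed set, which contains the end of the path. Let $v_1$ be the first such point on the path, and put $Z_1=c_{W'}(v_1)$. Let $N_1$ be a component of $N'$ whose support contains a segment of the path ending at $v_1$. The points before $v_1$ do not lie in $\Sigma_{Z_1}$, so $N_1\not\subset X_{Z_1}$. Hence $N_1\cap X_{Z_1}$ is a union of lines, and $v_1$ supports one of them.

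By minimality of $c$, the ray $v_1$ is a vertex of $W'$. It is not $w$, so $v_1(D_w)=0$. But $v(D_w)>0$, since $D_w$ is the preimage of $Z$. So the function $D_w$ is not constant on the path from $v$ to $v_1$.

Choose a rational value $\lambda$ which it takes on this part of the path, and which it does not take at any node of the triangulated graph $G$. Let $v_2$ be a point of the path before $v_1$ with $v_2(D_w)=\lambda$. Its center on $W'$ has codimension $c$.

Cut $W'$ by $D_w-\lambda\operatorname{div}s$ to obtain $W''$. By Lemma 2.3 iii), the center $Z_2$ of $v_2$ on $W''$ has codimension $c-1\geq2$. By Lemma 2.3 ii), the set $G\cap\Sigma_{Z_2}$ is finite. So the intersection of $X_{Z_2}$ with the limit of $N'$ is a union of lines, one of which has support $v_2$. This line is unexpected of depth $c-1$, a contradiction. ∎

### 4.4. Classification of all centers

**Theorem 4.4.** *Let $W$ be a crepant model. For every $t$, the map $Z\mapsto X_Z$ is an inclusion-reversing bijection from the log canonical centers of $(W,D_W)$ to the centers of $X(W,t)$.*

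*Proof.* Let $N$ be a center, let $0\neq P\in|N|$, and put $Z=c_W(P)$. We claim that
$$\Sigma_Z\subset|N|.\tag{4.2}$$
This is clear if $Z$ is a divisor. Otherwise $\Sigma_Z\cap\Delta$ has no isolated point, by Lemma 2.5. So if (4.2) fails, there is a rational ray $w\subset\Sigma_Z$ which is not in $|N|$ and is not a vertex of $W$.

Extract $w$, and let $N'$ be the limit of $N$. Since $c_W(w)\supset Z$, we have $P(D_w)>0$. By Lemma 3.5 iii), $N'$ contains a line on whose support $D_w$ is positive. By Theorem 4.3 this support is a vertex of the new model. The only vertex on which $D_w$ is positive is $w$. This contradicts $w\not\subset|N|=|N'|$, and proves (4.2).

By (4.2) and Proposition 3.3 ii), $N$ is a finite union of subschemes $X_Z$. Being irreducible, it is one of them.

Conversely, given $Z$, choose $P$ with center $Z$ and a component $N$ of $X_Z$ with $P\in|N|$. By (4.2), $N=X_Z$, so $X_Z$ is a center. Finally, $\Sigma_Z\subset\Sigma_{Z'}$ holds if and only if $Z\supset Z'$. ∎

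**Corollary 4.5.** *In the open case, for every $t$, the variety $X(S,t)$ is normal and has canonical singularities away from $E$.*

*Proof.* The only closed point of $S$ corresponds to the only irreducible component of $X(S,t)$. All other centers lie in $E$. Hence there is no conductor, and the complement of $E$ is klt. Its canonical sheaf is invertible, so it is canonical. ∎

## 5. KSBA stability of the mirror family

In this section we deduce stability of the individual mirrors from Theorem 4.4. We then describe the family over the secondary fan and prove Theorem A.

### 5.1. The theta divisor

**Theorem 5.1.** *Let $W$ be a crepant model on which $\operatorname{div}s$ is reduced, in the open or the compact case. Let $\theta=\sum_{h(P)=1}a_P\vartheta_P$, where $a_v\neq0$ for every vertex $v$ of $W$. Let $\overline E$ and $\Theta$ be the divisors on $\overline X=\overline X(W,t)$ defined by $E$ and $\theta$. Then $K_{\overline X}+\overline E\sim0$, and $(\overline X,\overline E+\epsilon\Theta)$ is KSBA stable for $0<\epsilon\ll1$.*

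*Proof.* Each vertex $v$ is an integral point of degree one. On the corresponding line, $\vartheta_v$ is non-zero and all other theta functions of degree one vanish, by Proposition 3.4. So $\theta$ does not vanish identically on this line. By Theorem 4.3 and Lemma 3.5 i), $\theta$ does not vanish identically on any center. Therefore $(X,E+\epsilon\operatorname{div}\theta)$ is semi-log-canonical for small $\epsilon$.

Since $\theta$ has degree one, $\mathbb G_m$ acts freely at the general point of every center. It also acts freely at the general point of every other divisor. Indeed, a non-trivial stabilizer there would act non-trivially on the generator of $\omega_X(E)$, which is invariant.

So $X\setminus\{0\}\to\overline X$ is a $\mathbb G_m$-torsor outside codimension two. It follows that $(\overline X,\overline E+\epsilon\Theta)$ is semi-log-canonical and that $K_{\overline X}+\overline E\sim0$. The divisor $\Theta$ is $\mathbb Q$-Cartier and ample. ∎

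In the compact case this is Theorem C.

### 5.2. The family over the secondary fan

From now on we are in the open case. We recall the family of [HKY, KWY], in a form which treats all cones at once.

Let $\Lambda=N^1(K/S)$. Since $K$ is birational over $S$ and carries a klt Calabi–Yau boundary, it is a relative Mori dream space [LM], and its Mori fan is complete. Fix an snc model $\pi:Y\to K$ dominating all the ample models. For $\omega\in\Lambda_{\mathbb Q}$ there is a decomposition
$$\pi^*\omega=M_\omega+F_\omega .$$
Here $F_\omega$ is an effective boundary $\mathbb Q$-divisor, the fixed part. The class $M_\omega$ is the pullback of an ample class on a crepant model $W_\omega$, whose boundary components are components of $D$. Both parts are linear in $\omega$ on each Mori chamber.

For $P\in\Sigma(\mathbb Z)$ put
$$\sigma_P(\omega)=P(F_\omega)=\min\{P(H): H\geq0,\ H\equiv\omega\}.$$
This is a non-negative convex piecewise linear function. If $v$ is a vertex of $W_\omega$, then $\sigma_v(\omega)=0$.

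The secondary fan $\mathrm{Sec}(K/S)$ is the coarsest subdivision of $\Lambda_{\mathbb R}$ on which all the $\sigma_P$ are linear. On the movable cone this is the definition of [HKY], by [HKY, Lemma 2.10]. On a bogus cone, write $\omega=\omega_0+\sum a_v[D_v]$, with $\omega_0$ movable and the $D_v$ contracted. Then $\sigma_P(\omega)=\sigma_P(\omega_0)+\sum a_vP(D_v)$. So the remaining cones are obtained by adding the exceptional rays to cones of the movable secondary fan, again as in [HKY].

**Lemma 5.2.** *$\mathrm{Sec}(K/S)$ is a complete projective fan of strictly convex cones.*

*Proof.* The function $\sigma_P$ is linear in $P$ on each cone defined by $Y$. So the maximal cones of $\mathrm{Sec}(K/S)$ are the domains of linearity of the convex function $\sigma=\sum\sigma_P$, summed over the generators of the rays defined by $Y$.

It remains to show that $\sigma(\omega)=\sigma(-\omega)=0$ implies $\omega=0$. In this situation there are effective $\mathbb Q$-divisors $H_\pm\equiv\pm\omega$ containing no log canonical center of $(K,D)$. A multiple of $H_++H_-$ is the divisor of a function $g$ on $S$. Then $P(g)=0$ for a valuation $P$ centered at the closed point, so $g$ is a unit. Hence $H_\pm=0$. ∎

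Let $\Lambda'\subset\Lambda$ be a sublattice of finite index on which $F_\omega$ is integral, and let $T$ be the toric variety of $\mathrm{Sec}(K/S)$ for this lattice. Passing to $\Lambda'$ replaces the toric stack of [KWY] by a finite cover, which affects neither stability nor finiteness.

Over the dense torus of $T$ we have the algebra of (M1), with $z^\beta$ read as the character $\omega\mapsto\pi^*\omega\cdot\beta$ of $\Lambda'$. For a maximal cone $\mathfrak c$, let $\sigma_P^{\mathfrak c}$ be the linear extension of $\sigma_P|_{\mathfrak c}$, and put $\vartheta_P^{\mathfrak c}=z^{-\sigma_P^{\mathfrak c}}\vartheta_P$. In this basis, a term of class $\beta$ has as its exponent the linear form which is given on $\mathfrak c$ by
$$\pi^*\omega\cdot\beta-\sigma_{P_1}(\omega)-\sigma_{P_2}(\omega)+\sigma_Q(\omega)=M_\omega\cdot\beta\ \geq0 .\tag{5.1}$$
Here we used (M4) for $F_\omega$.

So the $\vartheta^{\mathfrak c}_P$ are a basis of a graded algebra over the affine chart of $\mathfrak c$. These algebras glue to a sheaf of algebras
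$$\mathcal A=\bigoplus_{P\in\Sigma(\mathbb Z)}\mathcal L_P$$
on $T$, where $\mathcal L_P$ is the line bundle defined by $\sigma_P$.

The mirror family is $\overline{\mathcal X}=\operatorname{Proj}\mathcal A$, with boundary $\overline{\mathcal E}$ defined as in §3.1. The divisor $\Theta$ is the zero locus of
$$\sum_{h(v)=1}\vartheta_v=\sum_{h(v)=1}z^{\sigma_v^{\mathfrak c}}\,\vartheta_v^{\mathfrak c}.\tag{5.2}$$

### 5.3. Stability and finiteness

**Theorem 5.3.** *For $0<\epsilon\ll1$, the family $(\overline{\mathcal X},\overline{\mathcal E}+\epsilon\Theta)\to T$ is a family of KSBA stable pairs. The induced morphism from $T$ to the coarse moduli space is finite.*

*Proof.* Let $\tau\in T$ lie in the orbit of a face of a maximal cone $\mathfrak c$, and let $\omega$ be a rational point in the relative interior of this face. By (5.1), a term of class $\beta$ survives at $\tau$ exactly when $M_\omega\cdot\beta=0$, that is, when $\beta$ is contracted on $W_\omega$.

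Computing on a Mori chamber in $\mathfrak c$ shows that the exponent (5.1) depends linearly on $\beta$. So the surviving terms are weighted by a character $t$ of $N_1(Y)$. Thus the fiber of $\mathcal A$ at $\tau$ is $R(W_\omega,t)$.

If $v$ is a vertex of $W_\omega$, then $\sigma_v(\omega)=0$, so the coefficient of $\vartheta_v^{\mathfrak c}$ in (5.2) does not vanish at $\tau$. By Theorem 5.1, the fiber over $\tau$ is stable.

Only finitely many models $W_\omega$ occur. So the fibers of $\mathcal A$ are generated in bounded degree, and $\mathcal A$ is finitely generated. The ideal of the boundary is flat over $T$, and is the canonical module on each fiber by Proposition 3.2. Hence $K_{\overline{\mathcal X}/T}+\overline{\mathcal E}$ is $\mathbb Q$-Cartier, as is $\Theta$. By quasi-compactness, one $\epsilon$ works for all fibers. We obtain a stable family over the reduced base $T$, and so a morphism to the projective coarse moduli space [Kol23].

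Suppose that this morphism is not finite. The pullback of an ample class is then nef but not ample, so it has degree zero on a one-dimensional toric stratum $\Gamma\subset T$. After a finite cover of $\Gamma$, the family of pairs is a product. Therefore, for large and divisible $k$, the direct image of $\mathcal O(k\Theta)$ has degree zero on $\Gamma$.

This direct image is $\bigoplus_{h(P)=k}\mathcal L_P$. The degree of $\mathcal L_P$ on $\Gamma$ is the bend of $\sigma_P$ across the corresponding wall. It is non-negative by convexity. By the definition of the secondary fan it is positive for some $P$, and so for the multiple of $P$ of degree $k$. This is a contradiction. ∎

Together with Lemma 5.2, this proves Theorem A.

**Corollary 5.4.** *Let $M$ be an irreducible component of the coarse KSBA moduli space which contains the image of $T$. Then $\dim M\geq\operatorname{rank}\Lambda$. If equality holds, the projective toric variety $T$ is a finite cover of $M$, and the strata of every pair parametrized by $M$ are described by Theorem B.*

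*Proof.* The morphism $T\to M$ is finite and $T$ is proper. If the dimensions agree, the morphism is surjective. ∎
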